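\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\e}{e}
\DeclareMathOperator{\rank}{rank}
\title{The threshold for normality of digital sequences along Piatetski-Shapiro sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\mathbf u(m)$ be given by polynomials of bounded degree over $\FF_2$ in the binary digits of $m$. We determine a threshold $c_0\in[1,\infty]$ such that, for non-integer $c>1$, the sequence $n\mapsto\mathbf u(\floor{n^c})$ is normal if $c>c_0$ and is not normal if $c<c_0$. In particular, normality for exponents close to $1$ implies normality for all non-integer exponents $c>1$. The sequence $\mathbf u$ need not be automatic: digits at arbitrary distances may interact.
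\end{abstract}

\section{Introduction}
Write $m=\sum_i m_i2^i$ with $m_i\in\{0,1\}$. The Thue--Morse sequence $\mathbf t(m)=\sum_i m_i\bmod 2$ is a linear form in the digits, and the Rudin--Shapiro sequence $\sum_i m_im_{i+1}\bmod 2$ is a quadratic form. A binary sequence is \emph{normal} if every word of length $T$ has frequency $2^{-T}$ in it. Neither of these two sequences is normal, but both become normal when restricted to the squares. This was proved by Drmota, Mauduit and Rivat~\cite{DMR} and by M\"ullner~\cite{Mu}, following work of Mauduit and Rivat~\cite{MR09}.

The same behavior is expected along $\floor{n^c}$ for every non-integer $c>1$; see~\cite{D,K}. Mauduit and Rivat~\cite{MR05} found the mean value of all unimodular $q$-multiplicative functions along $\floor{n^c}$ for $c<7/5$. Deshouillers, Drmota and Morgenbesser~\cite{DDM} treated automatic sequences in the same range, and Morgenbesser~\cite{Mo} treated digit sums in bases that are large in terms of $c$. Spiegelhofer~\cite{S15} proved that $\mathbf t(\floor{n^c})$ is normal for $c<4/3$, and M\"ullner and Spiegelhofer~\cite{MS} reached $c<3/2$. For single letters, Spiegelhofer obtained the expected frequencies for $c<2$~\cite{S20} and along the cubes~\cite{S23}. Normality for $3/2\le c<2$ and letter frequencies for non-integer $c>2$ were left as open problems in~\cite{S20}.

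These results leave open which property of a digital sequence makes its subsequences normal, and how the answer depends on $c$. We answer both questions, apart from one critical exponent, for all sequences given by polynomials of bounded degree in the binary digits. There is exactly one obstruction. Near $m$, consecutive terms $\floor{n^c}$ are about $m^{1-1/c}$ apart. Normality fails if the sequence correlates with boundedly many digits on intervals longer than this by a power of $m$. It holds if there is no such correlation on intervals shorter by a power of $m$.

The works above use recurrences in the digits, which general polynomials do not have. Our starting point is Spiegelhofer's method~\cite{S20,S23} of removing blocks of digits by repeated differencing until a Gowers norm remains. We extend it to every $c$, and to interacting blocks, by an induction in the spirit of Bergelson's PET induction~\cite{B}. For automatic sequences, Gowers norms were estimated in~\cite{K,BKM}. We replace those estimates by an argument using Ramsey's theorem and polynomial sequences in finite groups (in the sense of Leibman~\cite{L}). The induction on the degree, which separates polynomials of high and low rank, follows an idea of Bogdanov and Viola~\cite{BV} in the form given by Kaufman and Lovett~\cite{KL}.

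We write $\e(x)=\exp(2\pi ix)$, $\|x\|$ for the distance from $x$ to $\ZZ$, $[Y]=\{1,\ldots,\floor Y\}$, and $\EE$ for averages and expectations. The digits of a real number are those of its integer part. Intervals of digit positions consist of integers. Polynomials in the digits are multilinear with coefficients in $\FF_2$, and a monomial is identified with the set of positions occurring in it. For a finite set $B$ put $\chi_B(m)=(-1)^{\sum_{i\in B}m_i}$. The operator $\EE_A$ averages over the digits in $A$ and keeps the others fixed.

Throughout, $c>1$ is not an integer, $N\to\infty$, $\nu=\log_2N$, and $\EE_n$ is the average over $N<n\le 2N$. We set $f_\tau(n)=(n+\tau)^c$ and $x_\tau(n)=\floor{f_\tau(n)}$. Implied constants may depend on all fixed parameters, but not on $N$ or on the coefficients of polynomials.

\section{The main results}
A sequence $\mathbf u:\NN\to\{0,1\}$ has \emph{digital degree at most $k$} if on each interval $[2^{L-1},2^L)$ it agrees with a polynomial of degree at most $k$ in the digits. The polynomials for different $L$ may be unrelated. For $0\le\ell\le L$ and $t\ge0$ put
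\[
C_t(\ell,L)=\EE_{0\le y<2^{L-\ell}}\ \max_{\substack{B\subseteq[0,\ell)\\ |B|\le t}}
\Bigl|\EE_{0\le x<2^\ell}(-1)^{\mathbf u(2^\ell y+x)}\chi_B(x)\Bigr|.
\]
By the triangle inequality this is non-increasing in $\ell$. Define
\[
\theta(\mathbf u)=\inf\Bigl\{\theta\in(0,1):\lim_{L\to\infty}C_t(\floor{\theta L},L)=0\text{ for every }t\Bigr\},
\]
with $\theta(\mathbf u)=1$ if the set is empty.

\begin{theorem}\label{thm:normal}
Let $\mathbf u$ have bounded digital degree and let $c>1$ be a non-integer. Then $n\mapsto\mathbf u(\floor{n^c})$ is normal if $1-1/c>\theta(\mathbf u)$, and it is not normal if $1-1/c<\theta(\mathbf u)$.
\end{theorem}

Thus the threshold is $c_0=1/(1-\theta(\mathbf u))$. Every threshold occurs: if $L$ denotes the number of digits of $m$, then $\mathbf u(m)=\sum_{i\ge\theta L}m_i$ has $\theta(\mathbf u)=\theta$. We have $\theta(\mathbf u)=0$ for the Thue--Morse and Rudin--Shapiro sequences, and also for
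\[
\sum_{i\ge1}m_im_{2i}\qquad\text{and}\qquad\sum_{i<L/2}m_im_{L-1-i}.
\]
Indeed, for small $\theta$ and almost all $y$, each of these four is, as a function of $x$, either linear in many digits or quadratic of large rank. So they are normal along $\floor{n^c}$ for all non-integer $c>1$.

Along the way we obtain a mean value formula of the kind proved in~\cite{MR05}.

\begin{theorem}\label{thm:mean}
Let $c>1$ be a non-integer and $k\ge1$. Uniformly over all polynomials $Q$ of degree at most $k$ in the digits,
\[
\sum_{1\le n\le N}(-1)^{Q(\floor{n^c})}=\frac1c\sum_{1\le m\le N^c}m^{1/c-1}(-1)^{Q(m)}+o(N).
\]
\end{theorem}

Both theorems will be deduced from two propositions. Let $W_1,\ldots,W_j$ be disjoint intervals of positions. We identify the digit strings on $W_i$ with the elements of $Z_i=\ZZ/2^{|W_i|}\ZZ$. For a real function $F$ of the digits in $W_1\cup\dots\cup W_j$ define
\[
\|F\|_s^{2^{js}}=\EE_{x_i\in Z_i,\ h_i\in Z_i^s}\prod_{\omega_1,\ldots,\omega_j\in\{0,1\}^s}F(x_1+\omega_1\cdot h_1,\ldots,x_j+\omega_j\cdot h_j).
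\]
For $j=1$ this is the Gowers norm of order $s$.

\begin{proposition}\label{prp:elim}
Let $c-1<\gamma'<\gamma<c$ and $k,T\ge1$. Put $\Lambda=\floor{\gamma\nu}$ and $y(n)=\floor{n^c/2^\Lambda}$. There are $\rho>0$ and $s\ge1$ with the following property.

Let $1\le j\le k$. For each $N$, let $W_1,\ldots,W_j\subseteq[0,\gamma'\nu)$ be disjoint intervals whose lengths tend to infinity and are at most $\rho\nu$. If $T>1$, assume that $W_1\subseteq[0,(\gamma'-1)\nu)$. Call a pair $(\tau,A)$ with $0\le\tau<T$, $A\subseteq[0,\Lambda)$ and $|A|\le k$ \emph{removable} if $\tau>0$ or if $A$ misses some $W_i$. For each integer $y$, let $F_y$ be a function of the digits in $\bigcup W_i$ and $\Phi_{y,\tau,A}$ a function of the digits in $A$, all with values in $[-1,1]$. If $\sup_y\|F_y\|_s\to0$, then
\[
\EE_n\,F_{y(n)}(x_0(n))\prod_{(\tau,A)\ \mathrm{removable}}\Phi_{y(n),\tau,A}(x_\tau(n))\to0.
\]
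\end{proposition}

Let $Q$ have degree at most $d$. If $d\ge2$, let $\rank_dQ$ be the least $r$ such that $Q=Q_0+\Gamma(Q_1,\ldots,Q_r)$ for some function $\Gamma$ and some polynomials $Q_i$ of degree less than $d$. If $d=1$, let $\rank_1Q$ be the number of variables occurring in $Q$. The rank depends only on the part of degree $d$, is subadditive, and does not increase when variables are fixed. Setting one variable to zero lowers it by at most $2$.

\begin{proposition}\label{prp:unif}
For all $k,s\ge1$ and $\eta>0$ there is an $r$ with the following property. Let $1\le d,j\le k$, and let $Q$ be a polynomial of degree at most $d$ in the digits in $W_1\cup\dots\cup W_j$, each of whose monomials meets every $W_i$. If $\rank_dQ\ge r$, then $\|(-1)^Q\|_s\le\eta$.
\end{proposition}

The next section collects lemmas, first on polynomials in the digits and then on exponential sums, and closes with an outline of the argument. The propositions are proved in Section~\ref{sec:props} and the theorems in Section~\ref{sec:thms}.

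\section{Auxiliary results}
We use the following standard consequence of the Cauchy--Schwarz inequality (compare~\cite{BNS}). Let $F,\Psi_1,\ldots,\Psi_m$ be real functions of independent variables $r_1,\ldots,r_m$, where $|\Psi_b|\le1$ and $\Psi_b$ does not depend on $r_b$. Then
\begin{equation}\label{eq:box}
\Bigl|\EE_rF(r)\prod_b\Psi_b(r)\Bigr|^{2^m}\le\EE_{r^0,r^1}\prod_{\omega\in\{0,1\}^m}F(r_1^{\omega_1},\ldots,r_m^{\omega_m}).
\end{equation}
The first lemma is~\cite[Theorem 2]{KL}; the case $d=1$ is trivial.

\begin{lemma}[Kaufman, Lovett]\label{lem:KL}
For all $d\ge1$ and $\eta>0$ there is an $r$ such that $|\EE(-1)^Q|\le\eta$ whenever $\deg Q\le d$ and $\rank_dQ\ge r$.
\end{lemma}

Large rank can be found in many disjoint places.

\begin{lemma}\label{lem:split}
Let $d,r,R\ge1$. Suppose that $\deg Q\le d$, that every monomial of $Q$ meets the interval $W$, and that $\rank_dQ$ is sufficiently large in terms of $d,r,R$. Then there are $R$ disjoint sets $A\subseteq W$, each a union of at most $d$ intervals, such that $Q$ has rank at least $r$ after the digits in $W\setminus A$ are set to zero.
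\end{lemma}
\begin{proof}
A \emph{system} is a tuple $\cI=(I_1,\ldots,I_m)$ of disjoint subintervals of $W$. Let $Q_\cI$ be the sum of the monomials of $Q$ that meet every $I_i$ and contain no other point of $W$. The rank of $\cI$ is $\rank_dQ_\cI$. We have $Q_{(W)}=Q$, and $Q_\cI=0$ if $m>d$. By inclusion--exclusion, $Q_\cI$ is a sum of $2^m$ restrictions of the polynomial in the statement with $A=\bigcup I_i$. It therefore suffices to find $R$ mutually disjoint systems of rank at least $2^dr$. These are obtained by iterating the following claim: for every $r$, the union of a system of sufficiently large rank contains two disjoint systems of rank at least $r$.

We prove the claim by downward induction on $m$. Let $r_1$ be a sufficient rank for systems of $m+1$ intervals, with $r_1=1$ if $m=d$. We may assume that cutting any $I_i$ in two gives a system of rank less than $r_1$. Shrinking intervals amounts to setting variables to zero, so this remains true after shrinking.

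Take a shrunken system of rank at least $3r_2$, where $r_2\ge r_1+2$, and move a cut through its $i$th interval. The polynomial of the system is the sum of three polynomials, belonging to the left part, the right part, and both parts. Stop when the first has rank at least $r_2$. Its rank is then at most $r_2+2$, so the second also has rank at least $r_2$.

Now start with two copies of $\cI$. For $i=1,\ldots,m$, cut the $i$th interval of each copy in this way. Keep the left part in the copy with the earlier cut and the right part in the other. The resulting systems are disjoint, and each rank has been divided by at most $3^m$.
\end{proof}

The next lemma allows us to move one vertex of a cube without moving the others. Fix $k,s\ge1$ and put
\[
s'=2^s-1,\qquad P=2^{ks'},\qquad K=P+s'.
\]
Let $\Omega=\{-K,\ldots,K\}^{s+1}$ and $V=\{v\in\ZZ:|v|\le(s+1)K\}$. For $\omega\in\{0,1\}^s$ define $\pi_\omega(x,h)=x+\omega\cdot h$, so that $\pi_\omega$ maps $\Omega$ to $V$. Let $\xi_1,\ldots,\xi_R$ be independent and uniform in $\Omega$, and put $v^\omega=(\pi_\omega\xi_a)_{a\le R}$. Let $v^{\omega,a}$ arise from $v^\omega$ by replacing the $a$th entry by $P$ if $\omega=0$, and by $0$ otherwise. A function $V^R\to\FF_2$ is \emph{$j$-local} if it is a sum of functions of at most $j$ coordinates.

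\begin{lemma}\label{lem:group}
If $R$ is sufficiently large in terms of $k,s,\eta$, then for all $k$-local $Q_\omega$ the functions $F_\omega=(-1)^{Q_\omega}$ satisfy
\begin{equation}\label{eq:replace}
\Bigl|\EE_\xi\prod_\omega F_\omega(v^\omega)-\EE_{a\in[R]}\EE_\xi\prod_\omega F_\omega(v^{\omega,a})\Bigr|\le\eta.
\end{equation}
\end{lemma}
\begin{proof}
Let $G$ be a finite group of exponent dividing $2^k$. By induction on $j\le k$ we prove~\eqref{eq:replace}, for $R$ large in terms of $k,s,j,G,\eta$, for all functions
\[
F_\omega(v)=\psi_\omega\bigl(g_{\omega,1}(v_1)\cdots g_{\omega,R}(v_R)\bigr)(-1)^{Q_\omega(v)},
\]
where $g_{\omega,a}:V\to G$, $\psi_\omega:G\to[-1,1]$, and $Q_\omega$ is $j$-local.

Let $j=0$. Put $D_{\omega,a}=g_{\omega,1}(0)\cdots g_{\omega,a}(0)$. Replacing $g_{\omega,a}$ by $D_{\omega,a-1}g_{\omega,a}D_{\omega,a}^{-1}$ and translating $\psi_\omega$, we may assume that $g_{\omega,a}(0)=1$. Let $H_a\le G^{2^s}$ be generated by the elements $\mathbf g_a(\xi)=(g_{\omega,a}(\pi_\omega\xi))_\omega$ with $\xi\in\Omega$. Listing the coordinate $\omega=0$ first, we claim that
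\begin{equation}\label{eq:member}
(g_{0,a}(P),1,\ldots,1)\in H_a.
\end{equation}
For each $\omega\ne0$ choose $i$ with $\omega_i=1$ and let $w_\omega=(1,-\mathbf e_i)$, where $\mathbf e_i$ is the $i$th unit vector. Then $\pi_\omega w_\omega=0$ and $\pi_0w_\omega=1$. Apply to $\mathbf g_a$ successively the $s'$ operations that replace $\mathbf g(\xi)$ by $\mathbf g(\xi+w_\omega)\mathbf g(\xi)^{-1}$, and evaluate at $\xi=(n,0)$ with $0\le n\le P$. All coordinates $\omega\ne0$ become trivial. Writing $\varphi=g_{0,a}$ and $\partial\varphi(n)=\varphi(n+1)\varphi(n)^{-1}$, we get
\[
\partial^{s'}\varphi(n)\in H':=\{g:(g,1,\ldots,1)\in H_a\}.
\]
The group $H'$ is normal in the first projection of $H_a$. Pass to the quotient, and continue $\varphi(0),\ldots,\varphi(K)$ to all $n\ge0$ by the recurrence $\partial^{s'}\varphi=1$. If $\partial\varphi$ has period $p$, then so has $\varphi(n+p)\varphi(n)^{-1}$, and hence $\varphi$ has period $2^kp$. Applying this observation $s'$ times, we see that $\varphi$ has period $P$. This proves~\eqref{eq:member}.

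Let $\mu_a$ be the law of $\mathbf g_1(\xi_1)\cdots\mathbf g_{a-1}(\xi_{a-1})$. It is a function on $G^{2^s}$, and $\mu_{a+1}$ is the average of its right translates $\mu_a\mathbf g_a(\xi)$. Hence
\[
\|\mu_a\|_{\ell^2}^2-\|\mu_{a+1}\|_{\ell^2}^2=\tfrac12\EE_{\xi,\xi'}\|\mu_a\mathbf g_a(\xi)-\mu_a\mathbf g_a(\xi')\|_{\ell^2}^2.
\]
The left sides sum to at most $1$. Since $\mathbf g_a(0)=1$ and every element of $H_a$ is a word of bounded length in the generators,
\[
\EE_{a\in[R]}\max_{h\in H_a}\|\mu_ah-\mu_a\|_{\ell^1}\ll R^{-1/2}.
\]
So, on average over $a$, replacing the $a$th factor by the element~\eqref{eq:member} changes the law of the whole product by $O(R^{-1/2})$. This is the case $j=0$.

Let $j\ge1$. Let $G_0$ be the group of elements with constant term $1$ in the free associative algebra $\FF_2\langle X_v:v\in V\rangle$ modulo words of length greater than $k$. Its exponent divides $2^k$, as $(1+X)^{2^k}=1+X^{2^k}$. Let $R'$ be sufficient for $j-1$, $G\times G_0$ and $\eta/2$.

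Color each $j$-element subset of $[R]$ by the tuple of functions $V^j\to\FF_2$ that it contributes to the $Q_\omega$. By Ramsey's theorem, all but boundedly many elements of $[R]$ can be partitioned into monochromatic sets of size $R'$. Take one such set $I$ and fix the $\xi_a$ with $a\notin I$. Then $Q_\omega$ becomes a $(j-1)$-local function plus
\[
\sum_{a_1<\dots<a_j\text{ in }I}q_\omega(v_{a_1},\ldots,v_{a_j})
\]
for some function $q_\omega$. This sum is determined by $\prod_{a\in I}(1+X_{v_a})\in G_0$. The fixed factors in $G$ can be absorbed into their neighbors. By induction,~\eqref{eq:replace} holds with error $\eta/2$ when $a$ is averaged over $I$. Averaging over the fixed variables and over the sets $I$ completes the proof.
\end{proof}

From now on, $\|\cdot\|_{L^2}$ refers to the uniform probability measure on digit strings.

\begin{lemma}\label{lem:window}
For all $k,s,\eta$ there are $R,M$ with the following property. Let $A_1,\ldots,A_R\subseteq[0,\ell)$ be disjoint sets, each a union of at most $k$ intervals. There are $A_a^\circ\subseteq A_a$ with $|A_a\setminus A_a^\circ|\le3kM$ such that every function $F=(-1)^Q$ on $\ZZ/2^\ell\ZZ$ with $\deg Q\le k$ satisfies
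\[
\|F\|_s^{2^s}\le\eta+\EE_{a\in[R]}\|\EE_{A_a^\circ}F\|_{L^2}.
\]
\end{lemma}
\begin{proof}
Take $R$ from Lemma~\ref{lem:group} with error $\eta/2$, and then take $M$ large, with $2^M\ge P$. Write $A_a$ as a disjoint union of at most $k$ intervals $[p,p')$ and discard those of length at most $3M$. Let $A_a^\circ$ be the union of the intervals $[p+M,p'-2M)$. Let $y_a$ be a random integer whose digits in the intervals $[p+M,p'-M)$ are uniform and whose other digits vanish. Let $z$ be uniform in $(\ZZ/2^\ell\ZZ)^{s+1}$, all choices being independent. Then $z+\sum_a\xi_ay_a/P$ is uniform, so
\[
\|F\|_s^{2^s}=\EE_{z,y,\xi}\prod_\omega F\Bigl(\pi_\omega z+\sum_av_a^\omega y_a/P\Bigr).
\]
With probability $1-O_{k,s,R}(2^{-M})$, the digit block of every $\pi_\omega z$ on every $[p,p')$ has distance more than $(s+1)K2^{p'-p-M}$ from both $0$ and $2^{p'-p}$. In this case, for any $v\in V^R$, adding $\sum v_ay_a/P$ causes no carry or borrow out of these intervals. Thus $Q(\pi_\omega z+\sum v_ay_a/P)$ is $k$-local in $v$, and Lemma~\ref{lem:group} applies.

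After the replacement at the index $a$, the variable $y_a$ occurs only in the factor $\omega=0$. That factor is $F(x+y_a)$, where $x$ is uniform and independent of $y_a$. Therefore
\[
\|F\|_s^{2^s}\le\eta/2+O(2^{-M})+\EE_a\EE_x|\EE_{y_a}F(x+y_a)|.
\]
For all but a proportion $O(2^{-M})$ of the $x$, the blocks of $x+y_a$ on the intervals $[p+M,p')$ run independently through $2^{p'-p-2M}$ consecutive values, and the other digits are fixed. Up to a proportion $O(2^{-M})$, this range is a disjoint union of subcubes with free digits $A_a^\circ$. Since $x+y_a$ is uniform, the last average is at most $\EE_a\EE_x|\EE_{A_a^\circ}F(x)|+O(2^{-M})$.
\end{proof}

We turn to exponential sums. The following form of Weyl's inequality is~\cite[Proposition 2.2]{GT}, with the lower bound on the side lengths discussed in the introduction of that note.

\begin{lemma}\label{lem:weyl}
For all $D,m$ there is a $B\ge1$ with the following property. Let $p(z)=\sum_e\theta_ez^e$ be a real polynomial of degree at most $D$ in $m$ variables, $0<\eta<1/2$, and $Y_1,\ldots,Y_m\ge\eta^{-B}$. If $|\EE_{z\in\prod[Y_i]}\e(p(z))|\ge\eta$, then some $h\in[\eta^{-B}]$ satisfies $\|h\theta_e\|\le\eta^{-B}\prod_iY_i^{-e_i}$ for all $e\ne0$.
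\end{lemma}

\begin{lemma}\label{lem:random}
Let $p$ be a random real polynomial of degree at most $D$ in $m$ variables, and let $\theta$ be its coefficient at a fixed nonconstant monomial. Suppose that $|\EE\e(h\theta)|\le1/Y$ for $h\in[Y]$, and that all $Y_i\ge Y$. Then
\[
\EE\bigl|\EE_{z\in\prod[Y_i]}\e(p(z))\bigr|\ll Y^{-\delta},
\]
where $\delta>0$ depends only on $D$ and $m$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:weyl}, the inner average is less than $Y^{-1/(4B)}$ unless $\|h\theta\|\le Y^{-3/4}$ for some $h\in[Y^{1/4}]$. By the Erd\H{o}s--Tur\'an inequality, each of these events has probability $O(Y^{-3/4})$.
\end{proof}

For $0<\eta<1/2$ put $\Delta_\eta(x)=\max(0,1-\|x\|/\eta)$. Its Fourier coefficients are nonnegative and sum to $1$. Those of frequency $|h|>Y$ sum to $O(1/(\eta Y))$.

\begin{lemma}\label{lem:bohr}
For all $a,m\ge1$ there is a $B$ such that, for all real $\theta_1,\ldots,\theta_m$, all $0<\eta<1/2$ and all $Y\ge\eta^{-B}$,
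\[
\EE_{\mu\in[Y]}\prod_i\Delta_\eta(\theta_i\mu^a)\ge\eta^B.
\]
\end{lemma}
\begin{proof}
We first recall the classical fact that some $\mu\in[\eta^{-C}]$, with $C=C(a,m)$, satisfies $\|\theta_i\mu^a\|\le\eta/2$ for all $i$. Let $m=1$ and let $Y_0$ be a large power of $1/\eta$. If there is no solution in $[Y_0]$, the Erd\H{o}s--Tur\'an inequality and Lemma~\ref{lem:weyl} give $h\le\eta^{-O(1)}$ with $\|h\theta_1\|\le\eta^{-O(1)}/Y_0$. But then $\mu=h$ is a solution. For $m>1$, choose $\mu_1$ with $\|\theta_1\mu_1^a\|\le\eta^{1+aC(a,m-1)}/2$ and apply induction to the remaining numbers $\theta_i\mu_1^a$.

Now apply this fact to the numbers $\theta_iq^a$ for each $q\in[Y\eta^C]$. Every product $q\mu$ arises at most $\eta^{-C}$ times, so there are $\gg Y\eta^{2C}$ solutions in $[Y]$.
\end{proof}

Given $c-1<\gamma'<\gamma<c$, put
\begin{equation}\label{eq:param}
\kappa=(\gamma-\gamma')/4,\qquad\beta=\gamma'+2\kappa-(c-1),\qquad\Lambda=\floor{\gamma\nu}.
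\end{equation}
Then $2\kappa<\beta<1-2\kappa$. The function $y(n)=\floor{n^c/2^\Lambda}$ has $O(N^{c-\gamma})$ jumps for $n\asymp N$. Hence, for all but a proportion $O(N^{-\kappa})$ of the $n\in(N,2N]$,
\begin{equation}\label{eq:top}
y(n+h)=y(n)\qquad\text{whenever }|h|\le2N^{\beta+\kappa}.
\end{equation}
Call $\alpha=(\alpha_0,\ldots,\alpha_{T-1})\in\RR^T$ \emph{admissible} in either of the following cases:
\begin{itemize}
\item $|\alpha_0|\ge N^{-\gamma'-\kappa}$ and all other entries vanish;
\item $|\alpha_0|\ge N^{1-\gamma'-\kappa}$ and at most one other entry is nonzero.
\end{itemize}
Positive integer multiples of admissible vectors are admissible. For vectors, $|\cdot|$ is the maximum norm.

\begin{lemma}\label{lem:slope}
There is a $\delta>0$ such that, for admissible $\alpha$ with $|\alpha|\le N$,
\[
\EE_n\EE_{q\in[N^\beta]}\e\Bigl(q\sum_\tau\alpha_\tau f_\tau'(n)\Bigr)\ll N^{-\delta}.
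\]
\end{lemma}
\begin{proof}
Write the sum over $\tau$ as $\xi(n)=\alpha_0f_0'(n)+\alpha'f_\tau'(n)$ with $\tau\ge1$. Put $Z=(|\alpha_0+\alpha'|+|\alpha'|/N)N^{c-1}$. Then $N^{\kappa-\beta}\le Z\ll N^c$. Let $j\ge0$ be minimal with $ZN^{-j}\le N^{-\kappa/2}$, and let $U=N^{1-\kappa/4}$. We have
\begin{equation}\label{eq:size}
ZN^{-j}N^\beta U^j\ge N^\kappa.
\end{equation}
For $j=0$ this is the lower bound on $Z$. For $j\ge1$ it follows from $ZN^{-j}>N^{-1-\kappa/2}$ and $\beta>2\kappa$.

Since $c\notin\ZZ$, the derivative $\xi^{(j)}(n)$ is a nonzero constant times
\[
n^{c-1-j}\bigl(\alpha_0+\alpha'+\alpha'\varphi(n)\bigr),\qquad\varphi(n)=(1+\tau/n)^{c-1-j}-1.
\]
Here $\varphi\ll1/N$ and $|\varphi'|\asymp N^{-2}$. So for all but $O(N^{1-\kappa/2})$ values of $n$,
\[
ZN^{-j-\kappa/2}\le|\xi^{(j)}(n)|\ll N^{-\kappa/2}.
\]
Replace $n$ by $n+z$ and average over $z\in[U]$, at a cost of $O(U/N)$. Up to $O(1/N)$, the phase $q\xi(n+z)$ is a polynomial of bounded degree in $(q,z)$. Its coefficient at $qz^j$ is $\theta=\xi^{(j)}(n)/j!$. For the nonexceptional $n$ and all $h\in[N^{\kappa/4}]$, we get $\|h\theta\|N^\beta U^j\gg N^{\kappa/2}$ from~\eqref{eq:size}. Lemma~\ref{lem:weyl} finishes the proof.
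\end{proof}

\begin{lemma}\label{lem:equi}
There is a $\delta>0$ such that, for $N^{-\gamma'}\le|\alpha|\le N^\delta$ and $|g|\le1$,
\[
\EE_n\,g(y(n))\e(\alpha n^c)\ll N^{-\delta}.
\]
Moreover, for $0\le p\le\Lambda$ and fixed $\tau$, the points $2^{-p}f_\tau(n)$ with $N<n\le2N$ have discrepancy $O(N^{-\delta})$ modulo $1$.
\end{lemma}
\begin{proof}
Replace $n$ by $n+qz$, where $q\in[N^\beta]$, $z\in[N^\eps]$ and $\eps$ is small. By~\eqref{eq:top} we may keep the factor $g(y(n))$. Up to $O(1/N)$, the phase is a polynomial of bounded degree in $z$ with linear coefficient $\alpha qf_0'(n)$. Lemmas~\ref{lem:slope} and~\ref{lem:random} give the first assertion. For the second, apply the first with $g=1$ and with $(\gamma,(\gamma+c)/2)$ in place of $(\gamma',\gamma)$, and use the Erd\H{o}s--Tur\'an inequality.
\end{proof}

\noindent\textbf{Idea of the proof of Proposition~\ref{prp:elim}.}
We cover $(N,2N]$ almost uniformly by progressions in a bounded number of variables $r_b$. Each variable is responsible for a family of removable pairs. Changing $r_b$ leaves their digits unchanged, while it adds to the digit block on one of the $W_i$ and fixes the other blocks. Then~\eqref{eq:box} removes all factors $\Phi$ at once.

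To construct the progressions, we first make each variable act linearly near the positions for which it is responsible. Its degree there is lowered one step at a time, by replacing it with many new variables, each responsible for fewer positions. This shortens the ranges only from one power of $N$ to another. The new differences are chosen at random, which keeps the linear coefficients equidistributed. In a last step we use this equidistribution to prescribe their digits.

\section{Proof of the propositions}\label{sec:props}
\noindent\textbf{Proof of Proposition~\ref{prp:elim}.}
We use the parameters~\eqref{eq:param}. Fix $D$ with $(D+1)(1-\beta-\kappa)\ge c+1$. A \emph{frame} has parameters $\eps>0$, $m\ge1$ and \emph{levels} $a_1,\ldots,a_m\in\{0,\ldots,D\}$, all independent of $N$. For each large $N$, it consists of a random affine map $n:\ZZ^m\to\ZZ$ and random real polynomials $G_0,\ldots,G_{T-1}$ of degree at most $D$ in $z=(z_1,\ldots,z_m)$, subject to the following conditions.
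\begin{enumerate}[(a)]
\item For $|z|\le N^\eps$ we have $G_\tau(z)=f_\tau(n(z))+O(1/N)$. Uniformly in these $z$, the law of $n(z)$ has total variation distance $o(1)$ from the uniform law on $(N,2N]$. With probability $1-o(1)$, the integer $y(n(z))$ is the same for all these $z$.
\item Let $\sigma_l=(\sigma_{l,\tau})_\tau$ be the vector of coefficients of the monomial $z_l$ in the $G_\tau$. Then $|\EE\e(\alpha\cdot\sigma_l)|\le N^{-\eps}$ for all $l$ and all admissible $\alpha$ with $|\alpha|\le N^\eps$.
\item Each set $P$ of at most $2k$ integers in $[0,\Lambda]$ is assigned a nonrandom index $l=l(P)$ with the following property. If $\theta z^e$ is a term of some $G_\tau$ with $e_l>a_l$ and $z^e\ne z_l$, then $\|2^{-\lambda}\theta\|\le N^{-\eps}$ for all $\lambda\in P$.
\end{enumerate}
A frame with $m=1$ and $a_1=D$ exists. Take $n(z)=n+qz$ with $n\in(N,2N]$ and $q\in[N^\beta]$ uniform, let $G_\tau$ be the Taylor polynomials, and take $\eps$ small. Then (a) follows from~\eqref{eq:top}, (b) is Lemma~\ref{lem:slope}, and (c) is empty.

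In each of the next two steps we start from a frame with parameter $\eps$, choose $\eps'>0$ sufficiently small in terms of its parameters, and put
\[
Y=\floor{N^{\eps/(4D)}},\qquad\eta=N^{-3\eps'},\qquad\ell=\lceil\eps'\nu\rceil.
\]
Let $\lambda^+$ be the least multiple of $\ell$ that is at least $\lambda$. Then
\begin{equation}\label{eq:round}
\|2^{-\lambda}\theta\|\le N^{\eps'}\|2^{-\lambda^+}\theta\|.
\end{equation}
The rounded sets $P^+=\{\lambda^+:\lambda\in P\}$ belong to the family $\mathcal B$ of subsets of $\{0,\ell,\ldots,\lceil c/\eps'\rceil\ell\}$ with at most $2k$ elements. The size of $\mathcal B$ is independent of $N$.

\medskip\noindent\emph{Step 1: lowering a level.}
Suppose that $a=a_i\ge1$. We replace $z_i$ by variables $z_b'$, $b\in\mathcal B$, of level $a-1$, and keep the other levels. Choose $t\in[Y]$ and $w\in[Y^2]$ uniformly, independently of each other and of the frame. Let $\Theta$ be the list of the numbers $\theta t^{\sum_{l\ne i}e_l}$, where $\theta z^e$ runs over the terms of the $G_\tau$ with $e_i=a$ and $z^e\ne z_i$. Given the frame and $t$, choose $\mu_b\in[Y]$ independently of $w$, with probabilities proportional to
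\begin{equation}\label{eq:weight}
\prod_{\vartheta\in\Theta}\prod_{\lambda\in b}\Delta_\eta(2^{-\lambda}\vartheta\mu^a).
\end{equation}
By Lemma~\ref{lem:bohr} this weight has mean at least $\eta^B$, where $B$ does not depend on $\eps'$. Substitute
\[
z_i=w+\sum_{b\in\mathcal B}\mu_bz_b',\qquad z_l=tz_l'\quad(l\ne i)
\]
in $n$ and in the $G_\tau$. Reassign each $P$ with $l(P)=i$ to $b=P^+$. We check that the result is a frame with parameter $\eps'$.

If $|z'|\le N^{\eps'}$, then $|z|\le2Y^2\le N^\eps$. The sum $\sum\mu_bz_b'$ is $o(Y^2)$ and is independent of $w$. Deleting it therefore changes the joint law of $z$ and the old frame by $o(1)$, and afterwards $z$ is independent of the old frame. This proves (a).

Each coefficient to be considered in (c) is a sum of boundedly many old coefficients covered by (c), multiplied by integers of size $O(Y^{2D})$. For the index $b$ there may be one further term $\vartheta\mu_b^a$ with $\vartheta\in\Theta$. By~\eqref{eq:round} and~\eqref{eq:weight}, the distance in (c) is $O(N^{-\eps/2}+N^{-2\eps'})$, which suffices.

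For (b), let $\alpha$ be admissible with $|\alpha|\le N^{\eps'}$. Put
\[
\Xi_l(w)=\sum_\tau\alpha_\tau\frac{\partial G_\tau}{\partial z_l}(w\mathbf e_i).
\]
By the old condition (b), the constant term $\Xi_l(0)=\alpha\cdot\sigma_l$ satisfies the hypothesis of Lemma~\ref{lem:random}. For $l\ne i$, the new value of $\alpha\cdot\sigma_l$ is $t\Xi_l(w)$. That lemma, applied to the monomial $t$, gives the bound $O(Y^{-\delta})$.

For the index $b$, the new value is $\mu_b\Xi_i(w)$. Expand~\eqref{eq:weight} in a Fourier series. We see that $|\EE\e(\mu_b\Xi_i(w))|$ is at most $\eta^{-B}$ times a convex combination of expressions
\[
\EE\bigl|\EE_{\mu\in[Y]}\e\bigl(\mu\Xi_i(w)+\mu^ap(t)\bigr)\bigr|.
\]
Here $p$ is a polynomial of degree at most $D-a$ depending on the old frame. If $a=1$, then $p(0)=0$, because the monomial $z_i$ was excluded from $\Theta$. By the Cauchy--Schwarz inequality, the square of such an expression is at most
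\[
\EE\,\EE_{t,w,\mu,\mu'}\e\bigl((\mu-\mu')\Xi_i(w)+(\mu^a-(\mu')^a)p(t)\bigr).
\]
For every $a$, the coefficient of the monomial $\mu$ in this phase is $\alpha\cdot\sigma_i$. Lemma~\ref{lem:random} gives the bound $O(\eta^{-B}Y^{-\delta/2})$ in (b). This is at most $N^{-\eps'}$ if $\eps'$ is small enough.

Apply this construction to all variables of level $D$, then to all variables of level $D-1$, and so on. After a number of steps independent of $N$, we obtain a frame in which every level is $0$.

\medskip\noindent\emph{Step 2: prescribing the linear coefficients.}
Take this frame, choose a new $\eps'$, and put $\rho=\eps'/2$. Write $W_i=[p_i,p_i')$. Consider the triples $(\tau,A,i)$ in which $(\tau,A)$ is removable and either $\tau=0$ and $A\cap W_i=\emptyset$, or $\tau>0$ and $i=1$. To such a triple attach the set
\[
P=\{p+1:p\in A\}\cup\{p_1',\ldots,p_j'\}
\]
and the \emph{type} $b=(\tau,i,l(P),P^+)$. There are at least two types, and their number is bounded by a constant $s$ independent of $N$ and of the $W_i$. Every $i$ occurs in some type, as one sees by taking $A=\emptyset$.

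We claim that with probability $1-o(1)$ there is, for each type $b=(\tau,i,l,P^+)$, a $\mu_b\in[Y]$ such that
\begin{equation}\label{eq:target}
\bigl\|2^{-\lambda}(\mu_b\sigma_{l,\tau'}-1_{\tau'=0}\,2^{p_i})\bigr\|\le\eta
\qquad(\lambda\in P^+,\ \tau'\in\{0,\tau\}).
\end{equation}
Let $S_1$ be the average over $\mu_b\in[Y]$ of the product of the corresponding values of $\Delta_\eta$. Let $S_0$ be the same average without the term $2^{p_i}$. By Lemma~\ref{lem:bohr}, $S_0\ge\eta^B$ with $B=B(k)$. By Fourier expansion, $S_1-S_0$ is a convex combination of terms
\[
\bigl(\e(-\alpha_02^{p_i})-1\bigr)\,\EE_{\mu\in[Y]}\e(\mu\,\alpha\cdot\sigma_l),
\qquad\alpha_{\tau'}=\sum_{\lambda\in P^+}h_{\tau',\lambda}2^{-\lambda},
\]
where $\alpha$ is supported on $\{0,\tau\}$. The terms with some $|h_{\tau',\lambda}|>Y$ contribute $O(1/(\eta Y))$. Among the others, those with admissible $\alpha$ have expected modulus $O(Y^{-\delta})$, by (b) and Lemma~\ref{lem:random}. If $\alpha$ is not admissible, then $|\alpha_0|2^{p_i}\le N^{-\kappa}$; for $\tau>0$ this uses the hypothesis on $W_1$. Hence, for small $\eps'$,
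\[
\EE|S_1-S_0|\ll(\eta Y)^{-1}+Y^{-\delta}+N^{-\kappa}=o(\eta^B).
\]
So $S_1>0$ with probability $1-o(1)$, as claimed. In the exceptional case put $\mu_b=0$.

Write $i(b)$ and $l(b)$ for the entries of a type. Fix a large integer $M$, and let $r=(r_b)$ range over the box $0\le r_b<2^{|W_{i(b)}|-M}$. Choose $w\in[Y^2]^m$ uniformly and independently of the frame, and define
\[
n_r=n(z),\qquad z_l=w_l+\sum_{l(b)=l}\mu_br_b.
\]
As in Step 1, the law of each $n_r$ is within $o(1)$ of the uniform law, uniformly in $r$. Suppose that~\eqref{eq:target} holds, that $(\tau,A,i)$ has type $b$, and that $r,r'$ differ only in the coordinate $b$. Since all levels are $0$, conditions (a) and (c), together with~\eqref{eq:round}, give
\begin{equation}\label{eq:move}
\bigl\|2^{-\lambda}\bigl(f_{\tau'}(n_r)-f_{\tau'}(n_{r'})-1_{\tau'=0}\,2^{p_i}(r_b-r_b')\bigr)\bigr\|\ll N^{-\eps'}
\end{equation}
for $\lambda\in P$ and $\tau'\in\{0,\tau\}$.

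\medskip\noindent\emph{Step 3: removing the factors.}
Let $X_i\in[0,2^{|W_i|})$ be the digit block of $x_0(n_0)$ on $W_i$. By Lemma~\ref{lem:equi}, for each $r$ we have, with probability $1-O(2^{-M})-o(1)$,
\begin{align}
\|2^{-p}f_\tau(n_r)\|&\ge N^{-\eps'/4}&&(0\le p\le\Lambda,\ 0\le\tau<T),\label{eq:safe}\\
X_i+s2^{|W_i|-M}&<2^{|W_i|}&&(1\le i\le j).\label{eq:nocarry}
\end{align}
Assume these conditions, as well as~\eqref{eq:target} and $y(n_r)=y(n_0)=:y$. By~\eqref{eq:safe}, if $0\le p<p'\le\Lambda$, then any number congruent to $f_\tau(n_r)+O(2^pN^{-\eps'/2})$ modulo $2^{p'}$ has the same digits in $[p,p')$ as $f_\tau(n_r)$. We use this twice.

First, pass from $0$ to $r$ one coordinate at a time and apply~\eqref{eq:move} with $\lambda=p_i'$. Since $2^{|W_i|}\le N^{\eps'/2}$, the block of $f_0(n_r)$ on $W_i$ is that of $f_0(n_0)+\sum_b2^{p_{i(b)}}r_b$. By~\eqref{eq:nocarry}, it equals $X_i+\sum_{i(b)=i}r_b$.

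Second, let $(\tau,A,i)$ have type $b$, and let $r'$ arise from $r$ by setting $r_b=0$. By~\eqref{eq:move}, the digits of $f_\tau(n_r)$ in $A$ are those of $f_\tau(n_{r'})+1_{\tau=0}2^{p_i}r_b$. We may also assume~\eqref{eq:safe} for the boundedly many vectors $r'$. Then the first observation and~\eqref{eq:nocarry} show that the added term changes digits only in $W_i$. Thus $x_\tau(n_r)$ and $x_\tau(n_{r'})$ have the same digits in $A$.

Assign each removable pair to one of its types. Outside the exceptional event, the function averaged in the proposition takes at $n_r$ the value
\[
F_y\Bigl(\bigl(X_i+\textstyle\sum_{i(b)=i}r_b\bigr)_{i\le j}\Bigr)\displaystyle\prod_b\Psi_b(r),
\]
where $|\Psi_b|\le1$ and $\Psi_b$ does not depend on $r_b$. We average this expression over $r$. Extend the range of each $r_b$ to the group $Z_{i(b)}$, absorbing the indicator of its original range into some $\Psi_{b'}$ with $b'\ne b$. This costs a factor of at most $2^{Ms}$. Now apply~\eqref{eq:box}. In $Z_i$ we obtain a uniform cube whose dimension, between $1$ and $s$, is the number of types with $i(b)=i$. By the Cauchy--Schwarz inequality, raising these dimensions to $s$ can only increase the resulting norm. The average in the proposition therefore has modulus at most
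\[
2^{Ms}\sup_y\|F_y\|_s+O(2^{-M})+o(1).
\]
Let $N\to\infty$ and then $M\to\infty$.\qed

\medskip
For disjoint sets $A_1,\ldots,A_j$, let $Q[A_1,\ldots,A_j]$ be the sum of the monomials of $Q$ that lie in $\bigcup A_i$ and meet every $A_i$.

\medskip\noindent\textbf{Proof of Proposition~\ref{prp:unif}.}
Put $F=(-1)^Q$. Let $0\le i\le j$, and let $A_h\subseteq W_h$ for $h\le i$. For $h\le i$, let $\mathbf X_h$ be a uniformly random pair $(x_h,x_h')$ of strings on $W_h$ that agree outside $A_h$. For $h>i$, let $\mathbf X_h$ be the family of vertices of a uniformly random $s$-dimensional cube in $Z_h$. Take these families independent, and define
\[
\cN(A_1,\ldots,A_i)=\EE\prod_{x\in\mathbf X_1\times\dots\times\mathbf X_j}F(x).
\]
We prove by downward induction on $i$ that
\begin{equation}\label{eq:N}
\cN(A_1,\ldots,A_i)\to0\quad\text{as}\quad\rank_dQ[A_1,\ldots,A_i,W_{i+1},\ldots,W_j]\to\infty,
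\end{equation}
uniformly in everything except $k$ and $s$. The case $i=0$ is the proposition.

Let $i=j$, and fix the digits outside $\bigcup A_h$. The product is $(-1)^{Q'}$, where $Q'$ has degree at most $d$ in the remaining digits of the $x_h$ and $x_h'$. Set the remaining digits of the $x_h'$ to zero. Every monomial that misses some $A_h$ now cancels, and the part of degree $d$ that is left is that of $Q[A_1,\ldots,A_j]$. So $\rank_dQ'\ge\rank_dQ[A_1,\ldots,A_j]$, and Lemma~\ref{lem:KL} applies.

Let $i<j$ and $\eta>0$, and take $R,M$ from Lemma~\ref{lem:window}. Apply Lemma~\ref{lem:split} to the polynomial in~\eqref{eq:N} and the interval $W_{i+1}$. We obtain disjoint sets $B_1,\ldots,B_R\subseteq W_{i+1}$ such that the rank still tends to infinity when $W_{i+1}$ is replaced by any $B_a$. The same holds for $B_a^\circ$, since at most $3kM$ further variables are set to zero. When all $\mathbf X_h$ with $h\ne i+1$ are fixed, the product has the form $\prod_{x\in\mathbf X_{i+1}}(-1)^{Q''(x)}$ with $\deg Q''\le k$. Lemma~\ref{lem:window} and the Cauchy--Schwarz inequality give
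\[
0\le\cN(A_1,\ldots,A_i)\le\eta+\bigl(\EE_a\,\cN(A_1,\ldots,A_i,B_a^\circ)\bigr)^{1/2}.
\]
The last term tends to zero by induction, and $\eta$ was arbitrary.\qed

\section{Proof of the theorems}\label{sec:thms}
Let $X=\floor{\xi^c}$, where $\xi$ is uniform in the real interval $(N,2N]$, and write $\langle F\rangle=\EE F(X)$. For $c-1<\gamma<c$ we note two elementary facts. First, up to total variation distance $O(N^{-\delta})$, the digits of $X$ below $\floor{\gamma\nu}$ are uniform and independent of the higher digits. Second, counting jumps as in~\eqref{eq:top}, we get
\begin{equation}\label{eq:high}
\EE_nF(x_0(n))=\langle F\rangle+O(N^{-\delta})
\end{equation}
if $F$ is bounded and depends only on the digits from position $\floor{\gamma\nu}$ on.

Fix $k\ge1$ and exponents $c-1<\gamma_0<\dots<\gamma_k<c$. We work in one of two settings:
\begin{enumerate}[(I)]
\item $T=1$ and $\gamma_*=\gamma_0$. We put $\cL(F)=\EE_nF(x_0(n))$.
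\item $T\ge1$ and $\gamma_*=\gamma_0-1>0$. We are given $\mathbf u$ of digital degree at most $k$ and a set $\mathcal T\subseteq[T-1]$. We put $U=(-1)^{\mathbf u}$ and
\[
\cL(F)=\EE_nF(x_0(n))\prod_{\tau\in\mathcal T}U(x_\tau(n)).
\]
\end{enumerate}
Let $\Lambda_j=\floor{\gamma_j\nu}$ and $\Lambda_*=\floor{\gamma_*\nu}$. Let $\rho$ be the least of the constants given by Proposition~\ref{prp:elim} for the pairs $(\gamma_{j-1},\gamma_j)$. Partition $[0,\Lambda_k)$ into \emph{windows} at the points $\floor{\beta\nu}$, where $\beta$ runs through a fixed subdivision of $[0,\gamma_k]$ of mesh less than $\rho$ that contains $\gamma_*$ and all $\gamma_j$. A window is \emph{low} if it lies below $\Lambda_*$.

The functions below depend on $N$. For $1\le j\le k$, we say that $F$ is of \emph{class $j$} if
\[
F(x)=g(y)(-1)^{Q_y(x)},\qquad y=\floor{x/2^{\Lambda_j}},
\]
where $g$ has values in $[-1,1]$, each $Q_y$ has degree at most $k$ in the digits below $\Lambda_j$, and every monomial that meets a low window meets at most $j$ windows. A set $S$ of $j$ windows is \emph{eligible} if it contains a low window and all its windows lie below $\Lambda_{j-1}$. We call $F$ \emph{uniform} if it is of some class $j$ and, for some fixed eligible $S$ and fixed $d$, the polynomials $Q_y[S]$ have degree at most $d$ and $\rank_dQ_y[S]\to\infty$, uniformly over the $y$ with $g(y)\ne0$. We call $F$ \emph{simple} if
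\[
F(x)=g(y)(-1)^{Q_y(x)}\chi_{B(y)}(x),\qquad y=\floor{x/2^{\Lambda_0}},
\]
where $g$ has values in $[-1,1]$, each $Q_y$ has degree at most $k$ in the digits in $[\Lambda_*,\Lambda_0)$, and the sets $B(y)\subseteq[0,\Lambda_*)$ have size bounded independently of $N$ and $y$.

\begin{lemma}\label{lem:decomp}
Let $F$ be of class $j$ along a sequence of values of $N$, and let $\eta>0$. Along a subsequence we can write $F=F_1+F_2+F_3$ as follows. The functions $F_1$ and $F_2$ are sums of a fixed number of uniform and of simple functions, respectively. Moreover $|F_3|\le H$, where $H$ is bounded, depends only on the digits from position $\Lambda_0$ on, and satisfies $\limsup\langle H^2\rangle^{1/2}\le\eta$.
\end{lemma}
\begin{proof}
For eligible $S$, let $d_S\in[k]$ bound the degree of $Q_y[S]$ for all $N$ and $y$. We use induction on $j$, and for fixed $j$ on $\sum_Sd_S$.

If all $d_S=1$ and $j\ge2$, then all $Q_y[S]$ vanish. So a monomial that meets $j$ windows, one of them low, must meet $[\Lambda_{j-1},\Lambda_j)$. Regarding the digits in this interval as part of $y$, we see that $F$ is of class $j-1$.

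Two cases remain. If some $d_S\ge2$, fix such an $S$ and put $r_N(y)=\rank_{d_S}Q_y[S]$. If $j=1$ and all $d_S=1$, put $r_N(y)=\max_S\rank_1Q_y[S]$. Let $y$ be distributed as $\floor{X/2^{\Lambda_j}}$. Pass to a subsequence along which, for every $r$, the probability of $r_N(y)\le r$ converges to a limit $\pi_r$. Put $\pi=\sup\pi_r$. Choose $r$ with $\pi-\pi_r\le\eta^2/4$, and choose $r_N^*\to\infty$ so slowly that the probability of $r_N(y)\le r_N^*$ tends to $\pi$. Split $F$ according to
\[
r_N(y)\le r,\qquad r<r_N(y)\le r_N^*,\qquad r_N(y)>r_N^*.
\]
The middle part goes into $F_3$. The last part is uniform; in the second case we first split it according to a window where the maximum is attained.

In the second case the first part is simple. In the first case, Fourier expansion of the function $(-1)^\Gamma$ from the definition of rank writes $(-1)^{Q_y[S]}$ as a combination of $2^r$ functions $(-1)^{Q'}$ with coefficients in $[-1,1]$. Here $Q'$ has degree less than $d_S$ and involves only the windows of $S$. Substituting, we obtain $2^r$ functions of class $j$ for which $d_S$ is smaller and the other eligible components are unchanged. Apply the induction hypothesis to each of them with error $2^{-r-1}\eta$.
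\end{proof}

\begin{lemma}\label{lem:orth}
If $F$ is uniform and $F'$ is simple, then $\cL(F)\to0$ and $\langle FF'\rangle\to0$.
\end{lemma}
\begin{proof}
Write $S=\{W_1,\ldots,W_j\}$ with $W_1$ low. Every monomial of $Q_y$ that does not belong to $Q_y[S]$ misses some $W_i$. For all but $o(N)$ values of $n$, the numbers $x_\tau(n)$ have the same digits from position $\Lambda_j$ on. Given these digits, $U(x_\tau(n))$ is a product of functions of at most $k$ lower digits. We can therefore apply Proposition~\ref{prp:elim} with $(\gamma',\gamma)=(\gamma_{j-1},\gamma_j)$ and $F_y=g(y)(-1)^{Q_y[S]}$. Its hypothesis holds by Proposition~\ref{prp:unif}. Hence $\cL(F)\to0$.

For the second assertion, fix $y$ with $g(y)\ne0$, and take the digits below $\Lambda_j$ uniform. Let $t$ bound the size of the sets $B$ occurring in $F'$. By Lemma~\ref{lem:split} there are $t+1$ disjoint sets $A\subseteq W_1$ with $\rank_dQ_y[A,W_2,\ldots,W_j]\to\infty$, uniformly in $y$. Once the digits outside $W_1$ are fixed, $B$ is determined and misses one of these sets $A$. Then $F'$ does not depend on the digits in that set. Thus
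\[
|\EE FF'|\le\sum_A\|\EE_AF\|_{L^2}.
\]
We have $\|\EE_AF\|_{L^2}^2=\EE F(x)F(x')$, where $x$ and $x'$ agree outside $A$. In this product the monomials missing $W_1$ cancel. Every other monomial outside $Q_y[S]$ misses one of $W_2,\ldots,W_j$. Applying~\eqref{eq:box} to these $j-1$ windows, and then Jensen's inequality, we get
\[
\|\EE_AF\|_{L^2}^{2^j}\le\cN(A,W_2,\ldots,W_j),
\]
where $\cN$ is formed from $Q_y[S]$. This tends to zero by~\eqref{eq:N}.
\end{proof}

\begin{lemma}\label{lem:local}
Let $c-1<\gamma<c$ and $\Lambda=\floor{\gamma\nu}$. Let $F(x)=g(y)(-1)^{Q_y(x)}$ with $y=\floor{x/2^\Lambda}$, where $g$ has values in $[-1,1]$ and each $Q_y$ has degree at most $k$ in the digits below $\Lambda$. Then $\EE_nF(x_0(n))=\langle F\rangle+o(1)$, uniformly in $F$.
\end{lemma}
\begin{proof}
Use setting (I) with $\gamma_k=\gamma$, so that $F$ is of class $k$. Suppose that the difference has modulus at least $3\eta$ along some sequence, and apply Lemma~\ref{lem:decomp}. Both averages of $F_1$ tend to zero, by Lemma~\ref{lem:orth} with $F'=1$. Both averages of $F_3$ have modulus at most $\eta+o(1)$, by~\eqref{eq:high}. It therefore suffices to prove the assertion for simple functions. In this setting they have the form $g(y)\chi_{B(y)}$, where $y=\floor{x/2^{\Lambda_0}}$ and $|B(y)|\le t$.

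There are $O(\nu^t)$ possible sets $B$. So it suffices to obtain an error $O(N^{-\delta})$ for a fixed $B$. Fix $c-1<\beta_0<\dots<\beta_{t+1}=\gamma_0$. The set $B$ misses one of the intervals $[\floor{\beta_i\nu},\floor{\beta_{i+1}\nu})$. Our function is then a function of the digits above this interval times $\chi_{B'}$, where $B'$ lies below it. If $B'$ is empty, use~\eqref{eq:high}.

Otherwise the mean over $X$ is $O(N^{-\delta})$. For the mean over $n$, note that $\chi_{B'}(x_0(n))$ is the product over $p\in B'$ of the square wave $(-1)^{\floor{2\xi}}$ at $\xi=2^{-p-1}n^c$. Replace the square wave by its Fej\'er mean of order $N^{\delta'}$, with $\delta'$ small. By the discrepancy bound in Lemma~\ref{lem:equi}, the total error is a negative power of $N$. The Fej\'er mean has only odd frequencies, and the moduli of its coefficients sum to $O(\nu)$. Every frequency $\alpha$ in the expanded product is thus an odd multiple of $2^{-1-\max B'}$, and $N^{-\beta_i}\le|\alpha|\ll N^{\delta'}$. The first part of Lemma~\ref{lem:equi}, for the pair $(\beta_i,\beta_{i+1})$, completes the proof.
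\end{proof}

Theorem~\ref{thm:mean} follows from Lemma~\ref{lem:local} by summing over dyadic intervals, since the $\xi$ with $\floor{\xi^c}=m$ form an interval of length $m^{1/c-1}/c+O(m^{1/c-2})$.

\medskip\noindent\textbf{Proof of Theorem~\ref{thm:normal}.}
Let $\mathbf u$ have digital degree at most $k$, and put $U=(-1)^{\mathbf u}$.

Suppose first that $1-1/c>\theta(\mathbf u)$. Use setting (II), with $\gamma_0$ so close to $c$ that $\gamma_*/c>\theta(\mathbf u)$. Expand the indicator of a word into products of signs, shift $n$, and sum over dyadic intervals. This shows that normality follows once $\cL(U)\to0$ for all $T$ and $\mathcal T$.

Let $L$ be minimal with $2^L>(2N)^c$. On each block $2^{\Lambda_*}y+[0,2^{\Lambda_*})$, a simple function $F'$ is a constant times some $\chi_B$ with $|B|\le t$. Moreover, $X$ takes each value with probability $O(2^{-L})$. Since $\Lambda_*/L\to\gamma_*/c>\theta(\mathbf u)$, we obtain
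\begin{equation}\label{eq:Uorth}
|\langle UF'\rangle|\ll C_t(\Lambda_*,L)+o(1)=o(1).
\end{equation}
On the relevant range, $U$ is of class $k$. Given $\eta>0$ and any sequence of values of $N$, write $U=F_1+F_2+F_3$ along a subsequence, as in Lemma~\ref{lem:decomp}. By~\eqref{eq:Uorth} and Lemma~\ref{lem:orth},
\[
\langle F_2^2\rangle=\langle UF_2\rangle-\langle F_1F_2\rangle-\langle F_3F_2\rangle\le\eta\langle F_2^2\rangle^{1/2}+o(1).
\]
Hence $\langle F_2^2\rangle\le\eta^2+o(1)$. The function $F_2^2$ is a sum of a fixed number of functions covered by Lemma~\ref{lem:local} with $\gamma=\gamma_0$. Therefore
\[
|\cL(F_2)|^2\le\EE_nF_2(x_0(n))^2\le\eta^2+o(1).
\]
Also $\cL(F_1)\to0$ by Lemma~\ref{lem:orth}, and $|\cL(F_3)|\le\eta+o(1)$ by~\eqref{eq:high}. Thus every sequence of values of $N$ has a subsequence along which $|\cL(U)|\le2\eta+o(1)$. It follows that $\cL(U)\to0$.

Suppose now that $1-1/c<\theta(\mathbf u)$. Choose $\theta$ strictly between these numbers, and choose $\gamma\in(c-1,\theta c)$. There are $t$ and $\eta>0$ such that $C_t(\floor{\theta L},L)\ge\eta$ for infinitely many $L$. The blocks below $\eta2^{L-1}$ contribute at most $\eta/2+o(1)$ to this average. The rest of $[0,2^L)$ is covered by boundedly many intervals $(N^c,(2N)^c]$ with $N^c\asymp2^L$, so one of these contributes $\gg1$. By the triangle inequality, this remains true for the smaller block length $2^\Lambda$, where $\Lambda=\floor{\gamma\nu}$. Choose on each such block the best set $B$ and the best sign. For a sequence of values of $N$, we obtain functions
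\[
F(x)=g(y)\chi_{B(y)}(x),\qquad y=\floor{x/2^\Lambda},\quad g(y)=\pm1,\quad|B(y)|\le t,
\]
with $\langle UF\rangle\gg1$. By Lemma~\ref{lem:local},
\begin{equation}\label{eq:corr}
\EE_nU(x_0(n))F(x_0(n))\gg1.
\end{equation}

Fix $T$. Let $p_n(\tau)$ be the Taylor polynomial of degree $d=\floor c$ of $\tau\mapsto(n+\tau)^c$. Its error for $\tau<T$ is $o(1)$. By Lemma~\ref{lem:equi} and~\eqref{eq:top}, for all but $o(N)$ values of $n$ we have $x_\tau(n)=\floor{p_n(\tau)}$ for all $\tau<T$, and these integers have the same $y$. Their digits at any one position form a word $(\floor{p(\tau)}\bmod2)_{\tau<T}$, where $p$ has degree at most $d$ and its coefficients may be reduced to $[0,2)$. The conditions $p(\tau)\in\ZZ$ define $O(T^{d+1})$ hyperplanes meeting $[0,2)^{d+1}$. Hence there are only $T^{O(1)}$ such words. So the words $(F(x_\tau(n)))_{\tau<T}$ belong to a set $\mathcal W$ of size $T^{O(1)}$ that does not depend on $N$.

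If $\mathbf u(\floor{n^c})$ were normal, the words $(U(x_\tau(n)))_{\tau<T}$ would be asymptotically distributed like independent uniform signs $(\epsilon_\tau)_{\tau<T}$. After averaging over $T$ shifts of $n$, the upper limit of the left side of~\eqref{eq:corr} would be at most
\[
\EE_\epsilon\max_{w\in\mathcal W}\Bigl|\frac1T\sum_{\tau<T}\epsilon_\tau w_\tau\Bigr|\ll\sqrt{\frac{\log T}T}.
\]
The last bound follows from Hoeffding's inequality, with a constant independent of $T$. For large $T$ this contradicts~\eqref{eq:corr}.\qed

\begin{remark}
We have not decided what happens at the critical exponent $1-1/c=\theta(\mathbf u)$. Our proof also gives no useful rate of convergence, since it relies on Ramsey's theorem and Lemma~\ref{lem:KL}. For the Thue--Morse sequence and $c<3/2$, a power saving is known~\cite{MS}. It would be interesting to obtain a power saving in Theorem~\ref{thm:mean}, and to prove that theorem for $\e(Q)$ when $Q$ is a polynomial in the digits with real coefficients. Lemma~\ref{lem:group} does not extend to that case as it stands, because its proof needs groups of bounded exponent.
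\end{remark}

\end{document}
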